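# Real moments of empirical dual volumes and a Busemann inequality for slabs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Paouris, Pivovarov and Simanjuntak proved that the integer moments of empirical dual volumes increase under Steiner symmetrization. We extend this, in every codimension, to all real moments above an explicit threshold. In codimension one we determine the exact ranges: the ball is a maximizer for every real $q>0$, and Steiner monotonicity holds if and only if $q\in\mathbb N\cup[n-1,\infty)$. We also prove Busemann's intersection inequality for slabs of any fixed width. As applications we obtain the $L_p$ Blaschke–Santaló inequality for all $-1<p<0$, and the Baernstein–Loss rearrangement conjecture for the $k$-plane transform when $q\ge k+1$.

## 1. Known and new results

Let $1\le m<n$ and let $C\subset\mathbb R^m$ be an origin-symmetric convex body. Let $X_1,\dots,X_N$ be independent with density $f$ on $\mathbb R^n$, and let $G$ be an independent $m\times n$ standard Gaussian matrix. Put
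$$Z(f)=\#\{i\le N: GX_i\in C\}.$$
We write $S_uf$ for the Steiner symmetral of $f$ in direction $u$, and $f^*$ for its symmetric decreasing rearrangement. The uniform probability measure on $S^{n-1}$ is $\sigma$, and $\omega_n$ is the volume of the unit ball.

If $f=\mathbf 1_K/|K|$ for a star body $K$, and $C=[-t,t]^m$, the empirical dual volumes of [PPS] satisfy
$$\mathbb E\,\widetilde V^{\,q}_{n-m,t,N}(K,q)=\Big(\frac{\omega_n|K|}{\omega_{n-m}N}\Big)^q\,\mathbb E\,Z(f)^q .$$
In this setting, [PPS, Theorem 1.3] states that for **positive integers** $q$,
$$\mathbb E\,Z(f)^q\le \mathbb E\,Z(S_uf)^q, \tag{1}$$
$$\mathbb E\,Z(f)^q\le \mathbb E\,Z(f^*)^q. \tag{2}$$
The proof expands the $q$-th power and applies an inequality from [CFPP] to each term. The case $m=1$, $q=n$ yields Busemann's intersection inequality [B] through a logarithmically renormalized limit [PPS, Theorem 1.4].

Our main theorem treats real exponents. Write $\Delta\phi(j)=\phi(j+1)-\phi(j)$.

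**Theorem 1.** Let $d=n-1$ if $C$ is a Euclidean ball (in particular if $m=1$), and let $d=m(n-1)$ otherwise.

**(a)** Suppose $\phi:\{0,\dots,N\}\to\mathbb R$ satisfies $\Delta^j\phi\ge0$, wherever defined, for $1\le j\le d+1$. Then for every density $f$ and direction $u$,
$$\mathbb E\,\phi(Z(f))\le\mathbb E\,\phi(Z(S_uf))\le\mathbb E\,\phi(Z(f^*)).$$
In particular, (1) and (2) hold for all $q\in\mathbb N\cup[d,\infty)$.

**(b)** For every $m$, every $C$ and every non-integer $q\in(0,n-1)$, inequality (1) fails for the uniform density on some star body, with $N=\lceil q\rceil+1$.

**(c)** If $m=1$, then (2) holds for every real $q>0$. For arbitrary $m$, it holds for $0<q\le\max(1,n-m-2)$.

Thus for $m=1$, and for Euclidean balls $C$ in all codimensions, the exponents for which (1) always holds are exactly $\mathbb N\cup[n-1,\infty)$. Taking $n-2<q<n-1$ in (b) shows that the order $d+1$ in (a) is optimal in these cases.

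The next theorem removes the Gaussian averaging over slab widths.

**Theorem 2.** Let $p_f(\theta,t)=\int_{\{|\langle x,\theta\rangle|\le t\}}f(x)\,dx$. For every density $f$, every $t>0$ and every $0<q\le n$,
$$\int_{S^{n-1}}p_f(\theta,t)^q\,d\sigma(\theta)\le\int_{S^{n-1}}p_{f^*}(\theta,t)^q\,d\sigma(\theta). \tag{3}$$
For $q=1,\dots,n$, the left side does not decrease under Steiner symmetrization. For each $q>n$, (3) is false in general.

For a star body, taking $q=n$, dividing by $(2t)^n$ and letting $t\to0$ gives Busemann's inequality directly.

Our method also removes integrality assumptions from two other problems. The dual $L_p$ centroid body $Z_p^\diamondsuit(f)$ has radial function $\big(\int|\langle x,\theta\rangle|^pf(x)\,dx\big)^{-1/p}$. The inequality $|Z_p^\diamondsuit(f)|\le|Z_p^\diamondsuit(f^*)|$ is due to Lutwak and Zhang [LZ] for $p\ge1$ (see [CFPP] for densities). Adamczak, Paouris, Pivovarov and Simanjuntak [APPS] proved it for $0\le p<1$, and for $-1<p<0$ **provided $n/|p|$ is an integer**. The remaining cases are recorded as open in [LMZ].

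**Theorem 3.** For every $p\in(-1,0)$ and every density $f$,
$$|Z_p^\diamondsuit(f)|\le|Z_p^\diamondsuit(S_uf)|\le|Z_p^\diamondsuit(f^*)|.$$

Let $T_kf(\pi)=\int_\pi f$ for affine $k$-planes $\pi$, where $1\le k<n$, and give the space of planes its motion-invariant measure. Baernstein and Loss [BL] conjectured that $\|T_kf\|_q\le\|T_kf^*\|_q$ for $1<q\le n+1$. For integer $q$ this goes back to Christ [C].

**Theorem 4.** For every integrable $f\ge0$ and every real $q\in[k+1,n+1]$, we have $\|T_kf\|_q\le\|T_kf^*\|_q$.

We do not treat equality cases. For $m\ge2$, the exponents not covered by Theorem 1 remain undecided.

The main new tool is Theorem 6, a version of Anderson's inequality [A] that needs sign conditions on derivatives only up to order $d+1$. Its proof adapts an idea from Royen's proof of the Gaussian correlation inequality [R]: differentiate a determinantal Laplace transform, and interpret the result using two extra Gaussian vectors.

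## 2. Reduction to sliding boxes

We use two standard facts. Marginals of log-concave functions are log-concave (Prékopa [P]). For each integrable $f\ge0$, some sequence of successive Steiner symmetrals of $f$ converges to $f^*$ in $L^1$ (see [V]).

Throughout, $U_0,U_1,\dots$ are independent and uniform on $[-1,1]$. Call a bounded Borel function $W:\mathbb R^N\to\mathbb R$ **centred** if, for all $l\in(0,\infty)^N$ and $v\in\mathbb R^N$, the function
$$\tau\longmapsto\mathbb E\,W(l_1U_1+\tau v_1,\dots,l_NU_N+\tau v_N)$$
is nonincreasing on $[0,\infty)$. Averages of uniformly bounded centred functions are centred. By Prékopa's theorem, bounded even log-concave functions are centred.

The following is the sliding argument of Brascamp, Lieb and Luttinger [BLL].

**Lemma 5.** If $W$ is centred and $f_1,\dots,f_N\ge0$ are integrable on $\mathbb R$, then
$$\int W(r)\prod_i f_i(r_i)\,dr\le\int W(r)\prod_i f_i^*(r_i)\,dr .$$

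*Proof.* By the layer-cake formula and $L^1$ approximation, assume $f_i=\mathbf 1_{A_i}$, where $A_i$ is a finite union of disjoint compact intervals. Multiply the midpoints of all these intervals by $\tau$, keeping their lengths. Decrease $\tau$ from $1$ until two intervals of the same $A_i$ touch, or until $\tau=0$. The integral is a sum of integrals of $W$ over boxes, and none of these decreases. Merge the touching intervals and repeat. After finitely many steps, each $A_i$ is a single interval with midpoint $0$. ∎

Now let $\mathcal W$ be a bounded Borel function on $(\mathbb R^n)^N$. Suppose that
$$r\mapsto\mathcal W(x_1'+r_1u,\dots,x_N'+r_Nu)\ \text{ is centred for all }u\in S^{n-1}\text{ and }x_i'\in u^\perp. \tag{4}$$
Lemma 5 and Fubini's theorem give the first inequality in
$$\int\mathcal W\,f^{\otimes N}\le\int\mathcal W\,(S_uf)^{\otimes N}\le\int\mathcal W\,(f^*)^{\otimes N}. \tag{5}$$
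The second follows by iteration and $L^1$ convergence. Our functions $\mathcal W$ will be rotation invariant, so it suffices to check (4) for $u=e_n$.

## 3. An Anderson inequality of finite order

Call a function $F\ge0$ **symmetric unimodal** if each set $\{F\ge s\}$, $s>0$, is closed, convex and origin-symmetric, possibly empty. For a set $B$ of indices, write $\partial_B=\prod_{i\in B}\partial_i$. Let $\mathcal M_r$ be the class of polynomials $\Psi$, in any number of variables, that are affine in each variable and satisfy
$$\partial_B\Psi\ge0\ \text{ on }[0,1]^N\quad\text{whenever }0\le|B|\le r,$$
where $N$ is the number of variables.

**Theorem 6.** Let $\Psi\in\mathcal M_{d+1}$. Let $F_1,\dots,F_N:\mathbb R^d\times\mathbb R\to[0,1]$ and $w:\mathbb R^d\to[0,\infty)$ be symmetric unimodal, with $w$ integrable. Then
$$J(\tau)=\int_{\mathbb R^d}w(y)\,\Psi\big(F_1(y,\tau),\dots,F_N(y,\tau)\big)\,dy$$
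is nonincreasing on $[0,\infty)$.

*Proof.* **Step 1: reduction to slabs.** Since $\Psi$ is affine in each variable, the layer-cake formula reduces us to $F_i=\mathbf 1_{K_i}$ and $w=\mathbf 1_{K_0}$, where all the sets are closed, convex and symmetric. If $K_i$ is empty for some $i\ge 1$, set the corresponding variable to zero; this preserves $\mathcal M_{d+1}$. The convex set $K_0$ has finite measure, so it is null or bounded. We may therefore assume $K_0\subset[-R,R]^d$ and $K_0\ne\varnothing$.

Each of $K_0\times\mathbb R,K_1,\dots,K_N$ is a countable intersection of slabs $\{L^2\le1\}$, with $L$ a linear form on $\mathbb R^{d+1}$. Among the forms defining $K_0\times\mathbb R$ we include $L_j=y_j/R$ for $1\le j\le d$. By dominated convergence we may assume that all the intersections are finite.

List all the forms, with repetitions, as $L_1,\dots,L_M$. Let $I_0,\dots,I_N$ be the corresponding partition of $\{1,\dots,M\}$, and put
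$$\widetilde\Psi(\xi)=\Big(\prod_{j\in I_0}\xi_j\Big)\,\Psi\Big(\prod_{j\in I_1}\xi_j,\dots,\prod_{j\in I_N}\xi_j\Big).$$
Each $\partial_B\widetilde\Psi$ is a monomial times a derivative $\partial_{B'}\Psi$ with $|B'|\le|B|$. Hence $\widetilde\Psi\in\mathcal M_{d+1}$. Moreover, $\widetilde\Psi$ is divisible by $\xi_1\cdots\xi_d$. With $h=\mathbf 1_{[0,1]}$ we have
$$J(\tau)=\int_{\mathbb R^d}H\big((L_j(y,\tau)^2)_{j\le M}\big)\,dy,\qquad H(s)=\widetilde\Psi\big(h(s_1),\dots,h(s_M)\big). \tag{6}$$

**Step 2: reduction to exponential sums.** For $s\ge0$, let
$$h_k(s)=\mathbb P\big(\mathrm{Bin}(k,e^{-s})\ge k/e-k^{2/3}\big).$$
This is nonincreasing in $s$. For large $k$ it is a polynomial in $e^{-s}$ without constant term, and Markov's inequality gives $h_k(s)\le3e^{-s}$. By Chebyshev's inequality, $h_k\to\mathbf 1_{[0,1]}$ at every point of $[0,\infty)$.

With $h=h_k$, the integrand in (6) is at most a constant times $e^{-|y|^2/R^2}$, uniformly in $k$. So it suffices to treat $h=h_k$. Then $H$ is a finite linear combination of functions $e^{-\langle\lambda,s\rangle}$, with all $\lambda_j\ge0$ and $\lambda_1,\dots,\lambda_d\ge1$. Also,
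$$(-1)^{d+1}\partial_BH=(\partial_B\widetilde\Psi)\prod_{j\in B}\big(-h'(s_j)\big)\ge0\qquad\text{when }|B|=d+1. \tag{7}$$

**Step 3: an identity for the derivative.** For $|B|=d+1$, let $D_B$ be the determinant of the forms $(L_j)_{j\in B}$. We claim that
$$J'(\tau)=-\frac{2\tau}{\pi^d}\sum_{|B|=d+1}D_B^2\int_{(\mathbb R^d)^3}(-1)^{d+1}\partial_BH(s)\,dy\,dy'\,dy'', \tag{8}$$
where
$$s_j=L_j(y,\tau)^2+L_j(y',0)^2+L_j(y'',0)^2 .$$

Both sides of (8) are linear in $H$, so it suffices to check $H(s)=e^{-\langle\lambda,s\rangle}$. Let $\widetilde A$ be the matrix of the quadratic form $\sum_j\lambda_jL_j^2$. Its upper left $d\times d$ block $A$ is positive definite. Completing the square gives
$$J(\tau)=\frac{\pi^{d/2}}{\sqrt{\det A}}\exp\Big(-\tau^2\frac{\det\widetilde A}{\det A}\Big),\qquad J'(\tau)=-2\tau\,\frac{\det\widetilde A}{\det A}\,J(\tau).$$
On the other hand, the integral in (8) equals
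$$\Big(\prod_{j\in B}\lambda_j\Big)\,J(\tau)\,\frac{\pi^d}{\det A}.$$
The Cauchy–Binet formula $\det\widetilde A=\sum_{|B|=d+1}D_B^2\prod_{j\in B}\lambda_j$ now proves (8).

By (7) and (8), $J'(\tau)\le0$ for $\tau\ge0$. ∎

**Corollary 7.** Let $w$ be as in Theorem 6, and suppose $\Delta^j\phi\ge0$ for $1\le j\le d+1$. Let $A_i:\mathbb R^d\to\mathbb R^m$ be linear, let $c\in\mathbb R^m$, and let $C_i\subset\mathbb R^m$ be closed symmetric convex sets, possibly empty. Then
$$W(r)=\int_{\mathbb R^d}w(y)\,\phi\Big(\sum_{i=1}^N\mathbf 1_{C_i}(A_iy+r_ic)\Big)\,dy$$
is centred.

*Proof.* Assume $\phi(0)=0$. Put $\Psi(p)=\mathbb E\,\phi(\sum_i\varepsilon_i)$, where the $\varepsilon_i$ are independent Bernoulli variables with means $p_i$. Then
$$\partial_B\Psi=\mathbb E\,\Delta^{|B|}\phi\Big(\sum_{i\notin B}\varepsilon_i\Big),$$
so $\Psi\in\mathcal M_{d+1}$. By independence of the $U_i$, the average $\mathbb E\,W((l_iU_i+\tau v_i)_i)$ equals the function $J(\tau)$ of Theorem 6, with
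$$F_i(y,\tau)=\mathbb P\big(A_iy+(l_iU_i+\tau v_i)c\in C_i\big).$$
Each $F_i$ is even. It is log-concave by Prékopa's theorem, and upper semicontinuous because $C_i$ is closed. Hence it is symmetric unimodal. ∎

For $\phi(x)=x^q$ with $q>0$, the mean value theorem for finite differences shows that
$$\Delta^j\phi\ \text{ has the sign of }\ q(q-1)\cdots(q-j+1). \tag{9}$$
So Corollary 7 applies to $x^q$ whenever $q\in\mathbb N\cup[d,\infty)$.

**Proof of Theorem 1(a).** We verify (4) for $\mathcal W=\mathbb E_G\,\phi(\sum_i\mathbf 1_C(Gx_i))$. Write $G=(G',a)$, where $a$ is the last column. Then
$$G(x_i'+r_ie_n)=G'x_i'+r_ia.$$
Condition on $a$ and apply Corollary 7 with $y=G'\in\mathbb R^{m(n-1)}$, with $w$ its Gaussian density, and with $A_iy=G'x_i'$ and $c=a$. This proves (4) for $d=m(n-1)$.

If $C$ is a Euclidean ball, invariance of $G'$ under orthogonal maps of $\mathbb R^m$ lets us assume $a=|a|e_1$. Condition also on rows $2,\dots,m$ of $G'$, and let $y\in\mathbb R^{n-1}$ be its first row. The condition $G'x_i'+r_ia\in C$ becomes $\langle y,x_i'\rangle+r_i|a|\in C_i$, where $C_i$ is a closed symmetric interval or is empty. So Corollary 7 applies with $d=n-1$.

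In both cases (5) finishes the proof. ∎

## 4. Slabs of fixed width and small exponents

The measure $\sigma$ has no unimodal density, so Theorem 2 needs a different argument. We lift the derivative to $S^{n+1}$ and use Archimedes' theorem twice. That theorem says that the uniform measure on $S^{j+1}$ projects to the uniform measure on the unit ball of $\mathbb R^j$. The degenerate case $l=0$ of the computation below is related to the spherical inequality of Fefferman, Jodeit and Perlman [FJP].

**Lemma 8.** Let $k\le n$, let $\varphi$ be an even log-concave Schwartz function on $\mathbb R^k$, and let $A:\mathbb R^{n-1}\to\mathbb R^k$ be linear. If $\theta=(\theta',\theta_n)$ is uniform on $S^{n-1}$, then $W(r)=\mathbb E\,\varphi(A\theta'+\theta_nr)$ is centred.

*Proof.* Fix $l$ and $v$, and put
$$Y=A\theta'+\theta_n\sum_{i=1}^kl_iU_ie_i,\qquad J(\tau)=\mathbb E\,\varphi(Y+\tau\theta_nv).$$
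Given $\theta_n$, the vector $Y$ is symmetric. Since the directional derivative $\partial_v\varphi$ is odd,
$$\begin{aligned}J'(\tau)&=\tfrac12\,\mathbb E\,\theta_n\big[\partial_v\varphi(Y+\tau\theta_nv)-\partial_v\varphi(Y-\tau\theta_nv)\big]\\&=\tau\,\mathbb E\,\theta_n^2\,\partial_v^2\varphi(Y+\tau\theta_nU_0v).\end{aligned}$$
Set $c_0=\tau v$ and $c_i=l_ie_i$ for $i\ge1$. By symmetry of the $U_i$,
$$J'(\tau)=\tau\,\mathbb E\,\theta_n^2\,\partial_v^2\varphi\Big(A\theta'+|\theta_n|\sum_{i=0}^kU_ic_i\Big). \tag{10}$$

Let $\zeta=(\zeta',\zeta'')\in\mathbb R^{n-1}\times\mathbb R^3$ be uniform on $S^{n+1}$. The densities of $|\theta_n|$ and $|\zeta''|$ are proportional to $(1-b^2)^{(n-3)/2}$ and $b^2(1-b^2)^{(n-3)/2}$ respectively. Given the value $b$, both $\theta'$ and $\zeta'$ are uniform on the sphere of radius $\sqrt{1-b^2}$. Since $\mathbb E\,\theta_n^2=1/n$, every bounded measurable $g$ satisfies
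$$\mathbb E\,\theta_n^2\,g(\theta',|\theta_n|)=\tfrac1n\,\mathbb E\,g(\zeta',|\zeta''|).$$

Next let $\eta_0,\dots,\eta_k$ be independent and uniform on $S^2$, and independent of $\zeta$. Given $\zeta$, the variables $\langle\eta_i,\zeta''\rangle$ are independent and uniform on $[-|\zeta''|,|\zeta''|]$. Therefore (10) becomes
$$J'(\tau)=\frac\tau n\,\mathbb E_\eta\,\mathbb E_\zeta\,\partial_v^2\varphi(M_\eta\zeta),\qquad M_\eta\zeta=A\zeta'+\sum_{i=0}^k\langle\eta_i,\zeta''\rangle c_i .$$

For fixed $\eta$, the map $M_\eta$ is linear and has rank at most $k\le n$. It therefore factors through the orthogonal projection onto an $n$-dimensional subspace of $\mathbb R^{n+2}$. The projection of $\zeta$ is uniform on the unit ball of that subspace. By Prékopa's theorem, $s\mapsto\mathbb E_\zeta\,\varphi(M_\eta\zeta+sv)$ is even and log-concave, so it is maximal at $s=0$. Thus $\mathbb E_\zeta\,\partial_v^2\varphi(M_\eta\zeta)\le0$, and $J'(\tau)\le0$ for $\tau\ge0$. ∎

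**Proof of Theorem 2.** Let $k\le n$ and $\varphi_j(z)=\exp(-\sum_{i\le k}(z_i/t)^{2j})$. By Lemma 8,
$$\mathcal W(x_1,\dots,x_k)=\int\varphi_j\big(\langle x_1,\theta\rangle,\dots,\langle x_k,\theta\rangle\big)\,d\sigma(\theta)$$
satisfies (4). Apply (5) and let $j\to\infty$. Since hyperplanes are null sets, this gives Steiner monotonicity and (3) for $q=k$. The function $p_{f^*}(\theta,t)$ does not depend on $\theta$, so Hölder's inequality gives (3) for all $0<q\le n$.

For sharpness, let $K$ be an origin-symmetric ellipsoid of volume $\omega_n$ that is not a ball, with support function $h_K$. Then $|K\cap\theta^\perp|=\omega_{n-1}/h_K(\theta)$ and $\int h_K^{-n}\,d\sigma=|K^\circ|/\omega_n=1$. For $q>n$, the strict form of Jensen's inequality gives $\int h_K^{-q}\,d\sigma>1$. So (3) fails for $f=\mathbf 1_K/|K|$ and small $t$. ∎

To pass to finite samples we need one more lemma.

**Lemma 9.** Let $k\in\mathbb N$, $0<q\le k$, and $\beta(p)=\mathbb E\,\mathrm{Bin}(N,p)^q$. Then $s\mapsto\beta(s^{1/k})$ is nondecreasing and concave on $[0,1]$.

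*Proof.* Let $Y\sim\mathrm{Bin}(N,p)$. Put $\delta_j=j^q-(j-1)^q$ for $j\ge1$, and $\delta_j=0$ otherwise. Differentiating the binomial sum gives
$$p\beta'(p)=\mathbb E\,Y\delta_Y\ge0,\qquad p^2\beta''(p)=\mathbb E\,Y(Y-1)(\delta_Y-\delta_{Y-1}).$$
The required concavity is equivalent to $p\beta''\le(k-1)\beta'$. So it suffices to show that
$$(j-k)\delta_j\le(j-1)\delta_{j-1}\qquad(j\ge1).$$
This is trivial for $j\le k$. If $j>k$ and $q\le1$, it follows from $\delta_j\le\delta_{j-1}$. If $j>k\ge q>1$, Bernoulli's inequality gives
$$\delta_{j-1}=q\int_{j-1}^j(x-1)^{q-1}dx\ge\Big(1-\frac1{j-1}\Big)^{k-1}\delta_j\ge\frac{j-k}{j-1}\,\delta_j .\qquad∎$$

**Proof of Theorem 1(c).** Write $G=(GG^T)^{1/2}V$. The matrix $V$ is distributed as the first $m$ rows of a Haar orthogonal matrix, and is independent of $GG^T$. Condition on $GG^T$ and put
$$D=(GG^T)^{-1/2}C,\qquad P_f(V)=\int\mathbf 1_D(Vx)f(x)\,dx.$$
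Then $P_{f^*}(V)$ is a constant $P_*$. Let $k=n$ if $m=1$, and $k=\max(1,n-m-2)$ otherwise. We claim that
$$\mathbb E\,P_f(V)^k\le P_*^k. \tag{11}$$

For $m=1$ this is Theorem 2. For $k=1$ it is the Hardy–Littlewood rearrangement inequality, since $\mathbb P(Vx\in D)$ is a nonincreasing function of $|x|$.

Suppose $k=n-m-2\ge2$, and write $V=(V',a)$. Given $a$, the matrix $V'$ is distributed as $(I-aa^T)^{1/2}O$, where $O$ consists of $m$ rows of a Haar matrix in $O(n-1)$. An $m\times k$ block $T$ of such a matrix has density proportional to $\det(I-TT^T)^{(n-m-k-2)/2}$ on the unit ball of the operator norm [E, Chapter 7]. For our $k$, it is uniform on that ball. Any points $x_1',\dots,x_k'\in\mathbb R^{n-1}$ lie in a $k$-dimensional subspace, so $(V'x_i')_{i\le k}$ is distributed as a linear image of $T$. By Prékopa's theorem,
$$r\mapsto\mathbb P\big(V'x_i'+r_ia\in D\text{ for all }i\le k\ \big|\ a\big)$$
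is even and log-concave, hence centred. Averaging over $a$ and applying (5) proves (11).

Given $G$, the count $Z(f)$ is binomial with parameter $P_f(V)$. For $0<q\le k$, Lemma 9, Jensen's inequality and (11) give
$$\mathbb E\,\beta(P_f(V))\le\beta\big((\mathbb E\,P_f(V)^k)^{1/k}\big)\le\beta(P_*).$$
Averaging over $GG^T$ gives (2). ∎

## 5. Proof of Theorem 1(b)

Let $q\in(0,n-1)$ be a non-integer, and let $k=N=\lceil q\rceil+1$, so that $2\le k\le n$. Put $\alpha_j=\Delta^j\phi(0)$ for $\phi(x)=x^q$. By (9), $\alpha_k<0$. For samples from a probability measure $\mu$, Newton's formula $Z^q=\sum_{j=1}^k\alpha_j\binom Zj$ gives
$$M(\mu):=\mathbb E\,Z^q=\sum_{j=1}^k\alpha_j\binom kj\,\mathbb E\big[\mu(G^{-1}C)^j\big].$$
The functional $M$ is weakly continuous, because $\mathbb P(Gx_1,\dots,Gx_j\in C)$ is a bounded continuous function of $(x_1,\dots,x_j)$.

**A measure on $k$ segments.** For $R>1$, define
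$$R_{k-1}=R,\qquad R_j=(R_{j+1}\cdots R_{k-1})^m\ \ (1\le j<k-1),\qquad \Pi=R_1\cdots R_{k-1}.$$
For $b\ge0$ and $1\le i\le k$, let
$$x_i'=\sum_{j=1}^{k-1}R_j\,i^{j-1}e_j\in e_n^\perp,\qquad x_i=x_i'\ \ (i<k),\qquad x_k=x_k'+be_n.$$
Let $\mu_b$ be the law of $\rho x_\iota$, where $\iota$ is uniform on $\{1,\dots,k\}$ and $\rho$ is independent with $\mathbb P(\rho\le r)=r^n$ on $[0,1]$. Then
$$\mu_b(G^{-1}C)=\frac1k\sum_{i=1}^kF(Gx_i),\qquad F(z)=\min(1,\|z\|_C^{-n}).$$
Since $m<n$, the function $F$ is integrable on $\mathbb R^m$.

Expanding the powers, $M(\mu_b)$ is the sum of the main term
$$\alpha_k\,k!\,k^{-k}\ \mathbb E\prod_{i=1}^kF(Gx_i)$$
and a linear combination, with coefficients depending only on $q$, of terms
$$\mathbb E\prod_{i\in I}F(Gx_i)^{\nu_i},\qquad 1\le|I|\le k-1,\quad\nu_i\ge1. \tag{12}$$

**The main term.** Substitute $y_j=R_jGe_j$ for $j<k$, and put $\ell_i(y)=\sum_{j<k}i^{j-1}y_j$. As $R\to\infty$, dominated convergence gives
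$$\Pi^m\,\mathbb E\prod_{i=1}^kF(Gx_i)\longrightarrow\Lambda(b):=(2\pi)^{-m(k-1)/2}\,\mathbb E\int F\big(\ell_k(y)+b\,Ge_n\big)\prod_{i<k}F(\ell_i(y))\,dy .$$
Here $\prod_{i<k}F(\ell_i(y))$ is integrable because the Vandermonde matrix is invertible. We have $\Lambda(0)>0$, and $\Lambda(b)\to0$ as $b\to\infty$. Fix $b$ with $\Lambda(b)<\Lambda(0)$.

**The other terms.** Let $|I|=j\le k-1$, and let $\Sigma$ be the Gram matrix of $(x_i')_{i\in I}$. Keeping only the first $j$ coordinates shows that $\Sigma\succeq Q\,\mathrm{diag}(R_1^2,\dots,R_j^2)\,Q^T$ for a fixed invertible Vandermonde matrix $Q$. Since $R_1\ge\dots\ge R_j$, there is $c>0$ independent of $R$ such that
$$\det\Sigma\ge c\,(R_1\cdots R_j)^2,\qquad\Sigma\succeq c\,R_j^2\,\mathrm{Id}.$$
The rows of $(Gx_i)_{i\in I}$ are independent Gaussian vectors with covariance $\Sigma+vv^T$, where $|v|\le b$. Let $g_b$ be their joint density. The characteristic functions satisfy $0\le\widehat g_b\le\widehat g_0$. Fourier inversion therefore gives
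$$\begin{aligned}\|g_0-g_b\|_\infty&\le g_0(0)-g_b(0)=g_0(0)\big(1-(1+v^T\Sigma^{-1}v)^{-m/2}\big)\\&=O\big((R_1\cdots R_j)^{-m}R_j^{-2}\big)=O(\Pi^{-m}/R).\end{aligned}$$
Since $F\le1$ is integrable, each term (12) changes by $O(\Pi^{-m}/R)$ when $b$ is replaced by $0$. Consequently,
$$\Pi^m\big(M(\mu_b)-M(\mu_0)\big)\longrightarrow\alpha_k\,k!\,k^{-k}\big(\Lambda(b)-\Lambda(0)\big)>0 .$$
Fix $R$ with $M(\mu_b)>M(\mu_0)$.

**Passing to star bodies.** The vectors $x_i$ have distinct directions. Around each segment $[0,x_i]$ take the spherical sector of radius $|x_i|$ and volume $\delta$. Approximate the radial function of their union from above by a positive continuous function. This gives a star body $K_\delta$ that lies in the $\delta$-neighbourhood of the union and adds volume at most $\delta^2$. The uniform measure on $K_\delta$ converges weakly to $\mu_b$ as $\delta\to0$.

No segment $[0,x_i]$ is parallel to $e_n$. Hence the total length of the intersection of $K_\delta$ with a line parallel to $e_n$ tends to zero, uniformly over such lines. Steiner symmetrization preserves the marginal on $e_n^\perp$. So the uniform measure on $S_{e_n}K_\delta$ converges weakly to the projection of $\mu_b$, which is $\mu_0$. By weak continuity of $M$, inequality (1) fails for $K_\delta$ when $\delta$ is small. ∎

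## 6. Proofs of Theorems 3 and 4

**Lemma 10.** Let $f\ge0$ be integrable on $\mathbb R^k\times\mathbb R$, let $\psi:\mathbb R^k\to\mathbb R^d$ be measurable, and let $w$ be as in Theorem 6. Let $h(s)=\mathbb P(T\ge|s|)$ for a positive random variable $T$. For every real $q\ge d$, the quantity
$$\int_{\mathbb R^d}w(y)\Big(\iint h\big(r-\langle\psi(x),y\rangle\big)f(x,r)\,dx\,dr\Big)^q dy$$
does not decrease when $f$ is Steiner symmetrized in the variable $r$.

*Proof.* Normalize $\int f=1$. Take independent samples $(x_i,r_i)$ from $f$ and independent copies $T_i$ of $T$. Condition on all $x_i$ and $T_i$, and apply Corollary 7 and Lemma 5. This shows that
$$\mathbb E\int w(y)\Big(\frac1N\sum_{i=1}^N\mathbf 1\{|r_i-\langle\psi(x_i),y\rangle|\le T_i\}\Big)^q dy$$
does not decrease under the symmetrization. Let $N\to\infty$, using the law of large numbers and dominated convergence. ∎

The two functionals considered below are defined for all integrable $f\ge0$. They are monotone in $f$ and continuous along increasing sequences. Symmetrizations preserve order, and $(S_uf)^*=f^*$. It therefore suffices to compare $f$ with $S_uf$ and with $f^*$ when $f$ is bounded and has bounded support.

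For such $f$, let $f_j\to f^*$ in $L^1$ be successive Steiner symmetrals. They are uniformly bounded and supported in a common ball.

**Proof of Theorem 3.** Put $\alpha=-p\in(0,1)$ and $q=n/\alpha>n$, and take $u=e_n$. Polar coordinates and the substitution $\theta=(-y,1)/\sqrt{1+|y|^2}$ give
$$\begin{aligned}|Z_p^\diamondsuit(f)|&=\omega_n\int_{S^{n-1}}\Big(\int|\langle x,\theta\rangle|^{-\alpha}f(x)\,dx\Big)^qd\sigma(\theta)\\&=\frac2n\int_{\mathbb R^{n-1}}\Big(\iint|r-\langle x',y\rangle|^{-\alpha}f(x',r)\,dx'\,dr\Big)^qdy .\end{aligned}$$
The Jacobian cancels because $\alpha q=n$. Apply Lemma 10 with
$$d=n-1,\qquad\psi(x')=x',\qquad w=\mathbf 1_{\{|y|\le R\}},\qquad h(s)=\min\big(1,(\varepsilon/|s|)^\alpha\big).$$
Multiply by $\varepsilon^{-n}$, and let $\varepsilon\downarrow0$ and $R\uparrow\infty$. Monotone convergence gives Steiner monotonicity.

The functions $x\mapsto|\langle x,\theta\rangle|^{-\alpha}$, $\theta\in S^{n-1}$, are uniformly integrable on each ball. Hence
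$$\int|\langle x,\theta\rangle|^{-\alpha}f_j(x)\,dx\longrightarrow\int|\langle x,\theta\rangle|^{-\alpha}f^*(x)\,dx$$
uniformly in $\theta$. Thus $|Z_p^\diamondsuit(f)|\le\lim_j|Z_p^\diamondsuit(f_j)|=|Z_p^\diamondsuit(f^*)|$. ∎

**Proof of Theorem 4.** Fix $u$. Almost every affine $k$-plane is uniquely a graph
$$\{z+x+(b+\langle a,x\rangle)u:\ x\in E\},$$
where $E\subset u^\perp$ is a $k$-dimensional subspace, $z\in u^\perp\cap E^\perp$, $a\in E$ and $b\in\mathbb R$. In these coordinates the invariant measure is
$$c\,(1+|a|^2)^{-(n+1)/2}\,da\,db\,dz\,dE.$$

To see this, take the direction space of the plane to be uniformly random. By rotation invariance about $u$, the subspace $E$ is uniform and $a$ is isotropic in $E$. The squared length of the projection of $u$ onto the direction space is $|a|^2/(1+|a|^2)$, and has the $\mathrm{Beta}(k/2,(n-k)/2)$ law. So $a$ has density proportional to $(1+|a|^2)^{-n/2}$. Lebesgue measure on the translates is $(1+|a|^2)^{-1/2}\,db\,dz$.

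The area element of the graph is $\sqrt{1+|a|^2}\,dx$. Therefore
$$\|T_kf\|_q^q=c\int(1+|a|^2)^{\frac{q-n-1}2}\Big(\int_Ef\big(z+x+(b+\langle a,x\rangle)u\big)\,dx\Big)^qda\,db\,dz\,dE .$$
Fix $E$ and $z$. Apply Lemma 10 to $(x,r)\mapsto f(z+x+ru)$, with $d=k+1$, $y=(a,b)$, and
$$\psi(x)=(x,1),\qquad h=\mathbf 1_{[-\varepsilon,\varepsilon]},\qquad w=(1+|a|^2)^{(q-n-1)/2}\,\mathbf 1_{\{|y|\le R\}}.$$
The weight is symmetric unimodal because $q\le n+1$. Divide by $(2\varepsilon)^q$ and let $\varepsilon\to0$, using Lebesgue differentiation in $b$ and bounded convergence. Then let $R\to\infty$ and integrate in $z$ and $E$. This gives $\|T_kf\|_q\le\|T_kS_uf\|_q$.

Finally, the functions $T_kf_j$ are uniformly bounded, and they converge to $T_kf^*$ in $L^1$ by Fubini's theorem. Hence they converge in $L^q$, and $\|T_kf\|_q\le\|T_kf^*\|_q$. ∎

## References

[A] T. W. Anderson, The integral of a symmetric unimodal function over a symmetric convex set and some probability inequalities, *Proc. Amer. Math. Soc.* 6 (1955).

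[APPS] R. Adamczak, G. Paouris, P. Pivovarov, P. Simanjuntak, From intersection bodies to dual centroid bodies: a stochastic approach to isoperimetry, arXiv:2211.16263.

[B] H. Busemann, Volume in terms of concurrent cross-sections, *Pacific J. Math.* 3 (1953).

[BL] A. Baernstein II, M. Loss, Some conjectures about $L^p$ norms of $k$-plane transforms, *Rend. Sem. Mat. Fis. Milano* 67 (1997).

[BLL] H. J. Brascamp, E. H. Lieb, J. M. Luttinger, A general rearrangement inequality for multiple integrals, *J. Funct. Anal.* 17 (1974).

[C] M. Christ, Estimates for the $k$-plane transform, *Indiana Univ. Math. J.* 33 (1984).

[CFPP] D. Cordero-Erausquin, M. Fradelizi, G. Paouris, P. Pivovarov, Volume of the polar of random sets and shadow systems, *Math. Ann.* 362 (2015).

[E] M. L. Eaton, *Group Invariance Applications in Statistics*, Institute of Mathematical Statistics, 1989.

[FJP] C. Fefferman, M. Jodeit, M. D. Perlman, A spherical surface measure inequality for convex sets, *Proc. Amer. Math. Soc.* 33 (1972).

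[LMZ] D. Langharst, A. Manui, A. Zvavitch, On the Fourier mean bodies of a convex body, arXiv:2601.20117.

[LZ] E. Lutwak, G. Zhang, Blaschke–Santaló inequalities, *J. Differential Geom.* 47 (1997).

[P] A. Prékopa, On logarithmic concave measures and functions, *Acta Sci. Math. (Szeged)* 34 (1973).

[PPS] G. Paouris, P. Pivovarov, P. Simanjuntak, Empirical dual volumes, arXiv:2608.06081.

[R] T. Royen, A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions, *Far East J. Theor. Stat.* 48 (2014).

[V] A. Volčič, Random Steiner symmetrizations of sets and functions, *Calc. Var. Partial Differential Equations* 46 (2013).
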